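\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Deep Holes of Reed-Solomon Codes of Any Length]{Deep Holes of Reed-Solomon Codes of Any Length: Structure and Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deep holes of Reed-Solomon codes over $\Fq$ are studied with no density assumption on the evaluation set, which may be as small as a power of $\log q$. If the dimension exceeds a fixed power of $\log q$, every deep hole is shown to be a rational function whose denominator has degree $(\log q)^{O(1)}$. The only exception occurs when nearly all evaluation points lie on a projective line over a proper subfield, and then a trace version of the statement holds. Outside this exception, and in particular for every evaluation set over a prime field, decoding an $[n,k]$ Reed-Solomon code at radius $n-k-t$ takes deterministic time $\exp(t(\log q)^{O(1)})$. Thus the deep hole problem, which is co\textbf{NP}-complete over exponentially large prime fields, is solvable in quasi-polynomial time over prime fields of polynomial size.
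\end{abstract}
\maketitle

\section{Introduction}

Let $\Fq$ be the field with $q$ elements. For a linear code $C\subseteq\Fq^n$ and a word $u\in\Fq^n$, the \emph{error distance} $d(u,C)$ is the least number of coordinates in which $u$ differs from a codeword. The largest error distance is the \emph{covering radius} of $C$, and the words attaining it are the \emph{deep holes} of $C$.

Let $S_j$ be the space of polynomials in $\Fq[x]$ of degree at most $j$, with $S_j=0$ for $j<0$. We regard its elements as binary forms of degree $j$. So $f\in S_j$ has a value at each point of $\PP(\Fq)=\Fq\cup\{\infty\}$, the value at $\infty$ being the coefficient of $x^j$.

\begin{definition}
Let $D\subseteq\PP(\Fq)$ have $n$ points and let $0<k<n$. The Reed-Solomon (RS) code with evaluation set $D$ and dimension $k$ is
\[
 RS(D,k)=\{(f(a))_{a\in D}\mid f\in S_{k-1}\}.
\]
For $k\ge n$ the same formula gives the whole space.
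\end{definition}

The covering radius is $n-k$ if $D\neq\PP(\Fq)$. For the projective RS code, where $D=\PP(\Fq)$, it is $n-k$ or $n-k-1$. Hence all deep holes satisfy
\begin{equation}\label{far}
 d(u,RS(D,k))>n-k-t
\end{equation}
with $t=2$. We study \eqref{far} for every integer $t\geq1$. It says that no codeword agrees with $u$ in $k+t$ positions.

Much is known for long codes. Cheng and Murray~\cite{CM} conjectured that the deep holes of $RS(\Fq,k)$ are the polynomials of degree $k$. Zhuang, Cheng and Li~\cite{ZCL} proved this over odd prime fields. With the necessary corrections in characteristic two, the conjecture was recently proved by Chen and Huang~\cite{CH} for $q>19683$ and by Fang~\cite{Fang} for all $q$. Kaipa~\cite{Kaipa} treated all affine evaluation sets when $k\geq\lfloor(q-1)/2\rfloor$, and further results on long codes are due to Fan~\cite{Fan}. Zhang and Wan~\cite{ZW} constructed deep holes of projective RS codes from irreducible polynomials of degree two and three. With Kaipa~\cite{ZWK} they completed the classification for redundancy four.

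For short codes the answer depends on the arithmetic of $D$. Zhang and Wan~\cite{ZW} showed that zero-sum-free evaluation sets carry extra deep holes of degree $k+1$. Still, all the deep holes constructed in~\cite{ZW} have a small denominator, in the following sense.

\begin{definition}
The \emph{rank} of a word $u$ with respect to $RS(D,k)$ is the least $\rho\geq0$ for which there is a non-zero $h\in S_\rho$ with
\[
 hu=(h(a)u_a)_{a\in D}\in RS(D,k+\rho).
\]
\end{definition}

Thus $u$ is a rational function $f/h$ away from the zeros of $h$. The condition is the key equation of Welch-Berlekamp decoding, and the rank is computed by linear algebra. Every deep hole constructed in~\cite{ZW} has rank at most $3$.

If $u$ has rank $\rho$ and agrees with a codeword $c$ in $k+\rho$ positions, then $h(u-c)=0$. So a word of rank $\rho$ either lies within distance $\rho$ of the code or satisfies \eqref{far} with $t=\rho$. The basic question is the converse.

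\begin{prob}\label{prob}
For an arbitrary evaluation set, must every deep hole have small rank? How hard is it to recognize the deep holes?
\end{prob}

The classifications in~\cite{ZCL,CH,Fang,Kaipa,ZWK} need $n$ to be at least about $q/2$. Methods based on the Weil bound, as in~\cite{LW}, give no information on sets of fewer than $\sqrt q$ points.

On the computational side, deciding \eqref{far} for $t=1$ is co\textbf{NP}-complete, by Guruswami and Vardy~\cite{GV} and Cheng and Murray~\cite{CM}. Gandikota, Ghazi and Grigorescu~\cite{GGG} extended this, over prime fields, to $t\le c\log n/\log\log n$. These three reductions use fields of exponential size. See Wan and Zhang~\cite{WZ} for recent work on the hardness of decoding. Over prime fields, Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} decode in polynomial time at constant rate when $t$ is a fixed positive fraction of $n$. Their result does not address small $t$.

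We answer the first question, up to a power of $\log q$, for all evaluation sets over all finite fields. A \emph{subline} of $\PP(\Fq)$ is the image of $\PP(F)$ under an element of $PGL_2(\Fq)$, where $F$ is a subfield. It is \emph{proper} if $F\ne\Fq$. Put
\[
 L=\lfloor\log_2q\rfloor+1,\qquad R=tL^{50}.
\]
Call $D$ \emph{$R$-spread} if more than $R$ of its points lie outside each proper subline. Over a prime field there are no proper sublines, and every set is $R$-spread.

\begin{thm}[Structure of deep holes]\label{main}
Let $D\subseteq\PP(\Fq)$, let $R\le k<n$, and let $u$ satisfy \eqref{far}.
\begin{enumerate}
\item If $D$ is $R$-spread, then $u$ has rank at most $R$.
\item In general there is a subfield $F\subseteq\Fq$ such that, after a projective change of coordinates, $D'=D\cap\PP(F)$ contains all but at most $RL$ points of $D$, and
\[
 \Tr_{\Fq/F}(hu)\big|_{D'}\in RS(D',k+R)
\]
for some non-zero $h\in S_R$.
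\end{enumerate}
\end{thm}

Here a change of coordinates moves the points of $D$ and multiplies the entries of words by non-zero constants. The examples in Section~\ref{sec:sharp} show that the bound on the rank, the bound on $k$ and the subline condition are all necessary up to powers of $\log q$.

\begin{thm}[Decoding near the covering radius]\label{alg}
There is a deterministic algorithm with running time $2^{O(tL^{51})}$ which does the following. Given an $R$-spread set $D$, any $k$ with $0<k\le n-t$, and a word $u$, it finds a codeword of $RS(D,k)$ within distance $n-k-t$ of $u$, or reports correctly that there is none.
\end{thm}

\begin{cor}\label{cor}
Deep holes of affine RS codes over prime fields of size $n^{O(1)}$ can be recognized in time $2^{(\log n)^{O(1)}}$. More generally, over prime fields $\mathbb F_p$ with $t\log p=n^{o(1)}$, decoding at radius $n-k-t$ takes time $2^{n^{o(1)}}$. So it is not \textbf{NP}-hard unless every problem in \textbf{NP} can be solved in time $2^{n^{o(1)}}$.
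\end{cor}

Both theorems come from a minor arc estimate for additive characters summed over polynomials that split over a small prescribed set (Theorem~\ref{minor}). For smooth polynomials with unrestricted factors, minor arc estimates can be found in~\cite{Merai}. Our proof counts the linear functionals with a large character sum. If there were many, they would contain a complete binary tree, and a high moment calculation shows that no such tree exists.

Three ideas are borrowed. Playing the additive and multiplicative structure of a large spectrum against each other goes back to Bourgain, Glibichuk and Konyagin~\cite{BGK}. The trees are a linear version of order shattering~\cite{ARS}. Lemma~\ref{konyagin} is a crude form of Konyagin's estimate for small multiplicative subgroups~\cite{Kon}, and its proof uses an argument of Dobrowolski~\cite{Dob}.

Section~\ref{sec:values} studies the values of random split polynomials, and Section~\ref{sec:sums} proves the character sum estimate. Theorem~\ref{main} is proved in Section~\ref{sec:structure} and Theorem~\ref{alg} in Section~\ref{sec:alg}.

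\section{Values of Split Polynomials}\label{sec:values}

In this section and the next, $\Fq$ is any finite field, $p$ is its characteristic, and $L>400$ is any integer with $q<2^L$. Put $N=L^5$.

\begin{definition}
A \emph{block} is a set of $N$ elements of $\Fq$ with at least $N/L^2$ points outside each proper subline. Blocks that occur together are always pairwise disjoint. A \emph{product} over blocks $B_1,\dots,B_\Delta$ is a polynomial $\prod_{i=1}^\Delta(x-a_i)$ with $a_i\in B_i$. A \emph{random product} is chosen uniformly from these $N^\Delta$ polynomials.
\end{definition}

Let $\Tr$ be the trace to $\mathbb F_p$. Call $a\in\Fq$ \emph{small} if $\Tr(a)$ is represented by an integer of absolute value at most $p/(2L)$, and \emph{large} otherwise. Our goal is to show that a random product very rarely has almost all of its values small.

\subsection{Values in cosets}
Let $\Theta_0$ be the set of elements of $\Fq^*$ of order at most $2L^2$, so that $|\Theta_0|\le4L^4$. The \emph{exceptional sets} are $\Theta_0$ and the groups $F^*$, where $F$ runs over the proper subfields. There are at most $L$ of them.

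\begin{lem}\label{coset}
Let $G$ be a random product over $\Delta$ blocks. Let $Y\subseteq\Fq$ be disjoint from the blocks, with $|Y|>3\Delta$. For every exceptional set $\Theta$ and all $c_y\in\Fq^*$,
\[
 \Pr\bigl[G(y)\in c_y\Theta\text{ for all }y\in Y\bigr]\le\exp\bigl(-\Delta/(2L^2)\bigr).
\]
\end{lem}

\begin{proof}
A product is determined by $\Delta$ of its values. So for $\Theta=\Theta_0$ the probability is at most $(4L^4/N)^\Delta$, which suffices.

Now let $\Theta=F^*$, and let $\sigma$ be the automorphism $a\mapsto a^{|F|}$. Let $\mathcal U$ be the set of products satisfying the conditions. We may assume that it is non-empty. Let $U\subseteq S_\Delta$ be its span over $\Fq$, and let $c$ be the codimension of $U$.

A family of products whose span has dimension $\delta\geq1$ has at most $N^{\delta-1}$ members. Indeed, choose a block in which the members do not all have the same root, and divide the family according to that root. Each of the at most $N$ classes spans a smaller space, because its members have a common zero which some other member lacks. The assertion follows by induction. Hence the probability is at most $N^{-c}$, and we may assume that $c<\Delta/4$.

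We first show that $\sigma$ agrees with a M\"obius transformation on most of $Y$. For $P\in U$, write $P=\sum a_iG_i$ with $G_i\in\mathcal U$, and put $P^*=\sum a_i^\sigma G_i$. Then
\[
 P(y)^\sigma=c_y^{\sigma}c_y^{-1}P^*(y)\qquad(y\in Y).
\]
In particular $P^*\ne0$ if $P\ne0$. For $1\le j\le\Delta-2c$, a dimension count gives a non-zero $P_j\in U$ with $x^jP_j\in U$. Put $f_j=(x^jP_j)^*$ and $g_j=P_j^*$. Then $f_j(y)=(y^\sigma)^jg_j(y)$ on $Y$. For $j<\Delta-2c$, the polynomial $f_{j+1}g_jg_1-f_jf_1g_{j+1}$ has degree at most $3\Delta$ and vanishes on $Y$, so it is zero. Therefore
\[
 f_j/g_j=\mu^j\quad(1\le j\le \Delta-2c),\qquad\text{where }\mu=f_1/g_1.
\]
Taking $j=\Delta-2c>\Delta/2$ gives $\deg\mu\le1$. Moreover $\mu(y)=y^\sigma$ on the set $Y'$ of points of $Y$ where $g_1\neq0$, and $|Y'|>2\Delta$. So $\mu$ is not constant, and $\mu\in PGL_2(\Fq)$.

Let $\varphi$ be the permutation of $\PP(\Fq)$ defined by $\mu(\varphi(a))=a^\sigma$. It fixes every point of $Y'$. If three of these are moved to $0,1,\infty$ by an element of $PGL_2(\Fq)$, then $\varphi$ becomes $\sigma$. So the fixed points of $\varphi$ form a proper subline.

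Fix $G_0\in\mathcal U$. For $G\in\mathcal U$, the function $f=G/G_0$ takes values in $F$ on $Y$. Let $f^\sigma$ be obtained by applying $\sigma$ to its coefficients. The rational functions $f^\sigma\circ\mu$ and $f$ have degree at most $\Delta$ and agree on $Y'$, so they are equal. Hence $f(\varphi(a))=f(a)^\sigma$, and the zeros of $f$ form a union of cycles of $\varphi$. Give each block one of four types, according to the root of $G$ in it:
\begin{enumerate}
\item it is the root of $G_0$;
\item it is a zero of $f$ fixed by $\varphi$;
\item it is a zero of $f$ on a longer cycle, and its block is the first to meet that cycle;
\item it is any other zero of $f$.
\end{enumerate}
Fix the types, and let $n_i$ be the number of blocks of type $(i)$. Then $n_4\ge n_3$, and the roots of type (3) determine those of type (4). So the proportion of all products that lie in $\mathcal U$ and have these types is at most
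\[
 N^{-n_1}(1-L^{-2})^{n_2}N^{-n_4}\le(1-L^{-2})^{n_2}N^{-(n_1+n_3+n_4)/2}.
\]
Summing over the types gives $(1-L^{-2}+3N^{-1/2})^\Delta\le\exp(-\Delta/(2L^2))$.
\end{proof}

\subsection{Values with small trace}

\begin{lem}\label{konyagin}
Let $\lambda\in\Fq^*\setminus\Theta_0$, let $z\in\Fq^*$, and let $\mathcal B$ be a basis of $\Fq$ over $\mathbb F_p$. Then $z\beta\lambda^j$ is large for some $\beta\in\mathcal B$ and some $0\le j\le9L^3$.
\end{lem}

\begin{proof}
Suppose that all these elements are small. For any $\theta\in\Fq^*$, two subset sums of $1,\theta,\dots,\theta^{L-1}$ coincide, since $2^L>q$. So $\theta$ is a root of a monic integer polynomial of degree less than $L$, with coefficients $0,\pm1$ and non-zero constant term. Put $\nu=8L^2$, and take such polynomials $P_1$ for $\lambda$ and $P_2$ for $\lambda^\nu$. Let $P\in\mathbb Z[T]$ be the monic greatest common divisor of $P_1(T)$ and $P_2(T^\nu)$ over $\mathbb Q$. It is a rational linear combination of polynomials $T^jP_1(T)$ and $T^jP_2(T^\nu)$ of degree at most $9L^3$.

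Fix $\beta\in\mathcal B$. Define a $\mathbb Q$-linear functional on the polynomials of degree at most $9L^3$ by sending $T^j$ to the integer of absolute value at most $p/(2L)$ that represents $\Tr(z\beta\lambda^j)$. Its value on $T^jP_1(T)$ or on $T^jP_2(T^\nu)$ is a multiple of $p$ of absolute value at most $p/2$, hence zero. So it vanishes on $P$, and $\Tr(z\beta P(\lambda))=0$. As this holds for all $\beta$, we get $P(\lambda)=0$.

Every complex root $\alpha$ of $P$ is non-zero. It satisfies $|\alpha|^\nu<2$, because $\alpha^\nu$ is a root of $P_2$. So the power sums $s_j$ of the roots of $P$ are integers with $|s_j|<2L$ for $j\le\nu$. Take a prime $\pi$ with $4L<\pi\le8L$. The congruence $s_{j\pi}\equiv s_j\pmod\pi$ forces $s_{j\pi}=s_j$ for $j\le L$. By Newton's identities, $\alpha\mapsto\alpha^\pi$ permutes the roots of $P$, so they are roots of unity.

Thus $P$ is a product of cyclotomic polynomials of degree less than $L$. The $i$-th cyclotomic polynomial has degree at least $\sqrt{i/2}$. Hence $\lambda^i=1$ for some $1\le i\le2L^2$, a contradiction.
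\end{proof}

\begin{lem}\label{onevalue}
Let $J=L^{25}$, and let $\eta_1,\dots,\eta_J$ be independent random elements of $\Fq^*$. Suppose that $\Pr[\eta_i\in c\Theta]\le1-L^{-4}$ for all $i$, all $c\in\Fq^*$ and all exceptional sets $\Theta$. Then for every $w\in\Fq^*$, the element $w\eta_1\cdots\eta_J$ is large with probability at least $4L^{-5}$.
\end{lem}

\begin{proof}
Put $P=\eta_1\cdots\eta_J$. By independence, the mutual informations $I(\eta_i;P)$ have sum at most the entropy of $P$, which is at most $\ln q<L$. Choose $i$ with $I(\eta_i;P)\le L/J$, and put $P'=P/\eta_i$. Let $a,a'$ be independent samples of $\eta_i$. By Pinsker's inequality, the total variation distance between the laws of $aP'$ and $a'P'$ has mean at most $\sqrt{2L/J}=\sqrt2L^{-12}$ over $a,a'$.

For each exceptional set $\Theta$ we have $a'/a\notin\Theta$ with probability at least $L^{-4}$. So there is $\lambda_\Theta\in\Fq^*\setminus\Theta$ such that the laws of $\lambda_\Theta P'$ and $P'$ are at distance at most $\sqrt2L^{-8}$. The same then holds for $\lambda_\Theta P$ and $P$.

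No proper subfield contains all the $\lambda_\Theta$. So $\Fq$ has a basis $\mathcal B$ over $\mathbb F_p$ whose members are products of fewer than $L$ of them, with repetitions allowed. Consider the elements $\omega=\beta\lambda_{\Theta_0}^j$ with $\beta\in\mathcal B$ and $0\le j\le9L^3$. There are at most $10L^4$ of them, and each is a product of at most $10L^3$ of the $\lambda_\Theta$. By Lemma~\ref{konyagin}, at least one of the elements $w\omega P$ is always large. So for some fixed $\omega$, the element $w\omega P$ is large with probability at least $1/(10L^4)$. By the triangle inequality, $wP$ is large with probability at least
\[
 \frac1{10L^4}-10L^3\cdot\sqrt2L^{-8}\ge4L^{-5}.\qedhere
\]
\end{proof}

From now on $A$ is a positive integer, and
\[
 d=AL^{35},\qquad m=AL^{37}.
\]

\begin{prop}\label{quiet}
Let $Q$ be a random product over $d$ blocks. Let $Y$ be a set of $m$ elements of $\Fq$ outside these blocks, and let $w_y\in\Fq^*$ for $y\in Y$. Call $Q$ \emph{quiet} if $w_yQ(y)$ is large for at most $mL^{-5}$ points $y\in Y$. Then $Q$ is quiet with probability at most $2^{-AL}$.
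\end{prop}

\begin{proof}
Put $s=AL^6$ and $\Delta=sL^4$, so that $d=J\Delta$. Write $Q=G_1\cdots G_J$, where the $G_i$ are independent random products over $\Delta$ blocks each.

Let $\mathcal U$ be a set of products over $\Delta$ of the blocks. Call it \emph{thick} if $|\mathcal U|\geq q^{-2s}N^\Delta$. Call $y\in Y$ \emph{stuck} for $\mathcal U$ and $\Theta$ if, for some $c_y\in\Fq^*$, more than a fraction $1-L^{-4}$ of the $G\in\mathcal U$ satisfy $G(y)\in c_y\Theta$.

We claim that fewer than $4\Delta$ points are stuck when $\mathcal U$ is thick. Otherwise take $4\Delta$ stuck points. A random member of $\mathcal U$ violates the condition at fewer than $4s$ of them on average. So at least half of the members violate it at no more than $8s$ of them. Since $4\Delta-8s>3\Delta$, Lemma~\ref{coset} gives
\[
 \tfrac12q^{-2s}\le\binom{4\Delta}{8s}e^{-\Delta/(2L^2)}\le(2L^4)^{8s}e^{-sL^2/2}.
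\]
This is false for $q<2^L$ and $L>400$, which proves the claim.

Now draw $y_1,\dots,y_s$ independently and uniformly from $Y$. After each draw, reveal the values of all the $G_i$ at the new point. Given what has been revealed, the $G_i$ are independent, and each is uniform on the class $\mathcal U_i$ of products having the revealed values. For given $y_1,\dots,y_s$ there are at most $q^s$ final classes for each $i$. So the probability that some $\mathcal U_i$ ever fails to be thick is at most $Jq^{-s}\le2^{-s}$; here $J\le q$ because the blocks are disjoint.

Suppose that all the classes are thick before the $j$-th draw. Then at most $4\Delta JL\le m/2$ points are stuck for some $\mathcal U_i$ and some $\Theta$. At any other point Lemma~\ref{onevalue} applies to $\eta_i=G_i(y)$. So $w_{y_j}Q(y_j)$ is large with conditional probability at least $2L^{-5}$. It follows that
\[
 \Pr\bigl[w_{y_j}Q(y_j)\text{ is small for all }j\bigr]\le(1-2L^{-5})^s+2^{-s}\le2(1-L^{-5})^{2s}.
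\]
Given a quiet $Q$, the same event has probability at least $(1-L^{-5})^s$. So $Q$ is quiet with probability at most $2(1-L^{-5})^s\le2e^{-AL}\le2^{-AL}$.
\end{proof}

\section{Character Sums over Split Polynomials}\label{sec:sums}

Let $\psi(a)=\exp(2\pi i\Tr(a)/p)$, and let $S_j^*$ be the dual space of $S_j$. For $X\in S_j^*$ and $g\in S_i$, define $gX\in S_{j-i}^*$ by $(gX)(f)=X(gf)$. The kernel of $X\mapsto(x-y)X$ is spanned by the evaluation functional $\ev_y$. The \emph{bias} of $X\in S_j^*$ over $j$ given blocks is
\[
 \bigl|\E_G\,\psi(X(G))\bigr|,
\]
where $G$ is a random product over these blocks. We show that very few functionals have large bias.

\subsection{Trees of functionals}

\begin{definition}
Let $y_1,\dots,y_b\in\Fq$ be distinct, and put $\Pi_j=\prod_{i<j}(x-y_i)$. A \emph{tree of depth $b$ with nodes $y_1,\dots,y_b$} is a family $(X_\varepsilon)_{\varepsilon\in\{0,1\}^b}$ of functionals on a common space $S_l$, $l\ge b$, such that for $1\le j\le b$,
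\begin{equation}\label{tree}
 \Pi_jX_\varepsilon=Z_j+\varepsilon_j\kappa_j\ev_{y_j},
\end{equation}
where the functional $Z_j$ and the scalar $\kappa_j\ne0$ depend only on $\varepsilon_{j+1},\dots,\varepsilon_b$. The $X_\varepsilon$ are the \emph{leaves}. The functional $\Pi_{b+1}X_\varepsilon$ does not depend on $\varepsilon$ and is called the \emph{base}.
\end{definition}

\begin{prop}\label{notree}
Let $b\ge AL^{39}$, and let $(X_\varepsilon)$ be a tree of depth $b$ in $S_{b+d}^*$. Take $b+d$ blocks, of which $d$ contain no node of the tree. Then the average bias of the leaves over these $b+d$ blocks is at most $2^{-A-1}$.
\end{prop}

\begin{proof}
Suppose that the average bias is larger. Let $Q$ be a random product over the $d$ distinguished blocks, and let $G,G'$ be independent random products over the other $b$ blocks. Put $H=G-G'\in S_{b-1}$ and $\phi(f)=\E_\varepsilon\psi(X_\varepsilon(f))$. By the Cauchy-Schwarz inequality,
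\[
 2^{-2A-2}\le\E_{\varepsilon,Q}\bigl|\E_G\psi(X_\varepsilon(QG))\bigr|^2=\E_{H,Q}\,\phi(QH).
\]
Put $K=L^{38}$ and $\eta=2^{-8AK}$. By Jensen's inequality,
\[
 \eta\le\E_H\bigl(\E_Q|\phi(QH)|^2\bigr)^K.
\]
Take independent copies $Q_1,\dots,Q_K$ of $Q$ and independent random leaves $X_i=X_{\varepsilon^{(i)}}$ and $X_i'$, for $1\le i\le K$. Define a random functional $W\in S_{b-1}^*$ by
\[
 W(f)=\sum_{i=1}^K(X_i-X_i')(Q_if).
\]
For $w\in S_{b-1}^*$ put $\nu(w)=\E_H\psi(w(H))=|\E_G\psi(w(G-x^b))|^2$. Then
\begin{equation}\label{moment}
 \eta\le\E_W\nu(W),\qquad0\le\nu\le1,\qquad\sum_w\nu(w)=q^b\Pr[H=0]=q^bN^{-b}.
\end{equation}
We show that $W$ is too evenly distributed for this to hold.

Let $\kappa_{ij}$ be the scalar $\kappa_j$ in \eqref{tree} for the leaf $X_i$, and put $v_{ij}=\kappa_{ij}Q_i(y_j)$. Call the level $j$ \emph{bad} if there is $z\in\Fq^*$ such that $zv_{ij}$ is large for fewer than $L^3$ indices $i$. Let $\mathcal E$ be the event that at least $m$ levels are bad.

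\medskip
\textbf{Fact 1.} $\Pr[\mathcal E]\le\eta/2$.
\medskip

Fix the leaves, and hence the $\kappa_{ij}$. There are at most $(bq)^m\le q^{2m}\le2^{2AK}$ ways to choose $m$ levels and an element $z_j\neq0$ for each. Suppose that such a choice witnesses $\mathcal E$. Then fewer than $mL^3$ of the corresponding elements $z_j\kappa_{ij}Q_i(y_j)$ are large. So for all but at most $L^8\le K/2$ indices $i$, the product $Q_i$ is quiet for these $m$ nodes and the weights $z_j\kappa_{ij}$. The $Q_i$ are independent, so Proposition~\ref{quiet} gives
\[
 \Pr[\mathcal E]\le2^{2AK}\cdot2^K\cdot2^{-ALK/2}\le\eta/2.
\]

\medskip
\textbf{Fact 2.} For every $w$, we have $\Pr[W=w\text{ and not }\mathcal E]\le(2/q)^{b-m}$.
\medskip

Fix the $Q_i$ and the $X_i'$. Reveal the bits $\varepsilon_j^{(1)},\dots,\varepsilon_j^{(K)}$ for $j=b,b-1,\dots,1$ in turn. By \eqref{tree},
\[
 W(\Pi_j)=c_j+\sum_{i=1}^K\varepsilon_j^{(i)}v_{ij},
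\]
where $c_j$ and the $v_{ij}$ are known before the bits of level $j$ are revealed. In particular, it is known by then whether level $j$ is bad.

If $a$ is large, then $|1+\psi(a)|/2\le\cos(\pi/(2L))\le\exp(-L^{-2})$. So at a level which is not bad, every $z\ne0$ satisfies
\[
 \prod_{i=1}^K\frac{|1+\psi(zv_{ij})|}2\le e^{-L}<\frac1q.
\]
By Fourier inversion, $W(\Pi_j)$ then takes each value with conditional probability at most $2/q$. Let $\gamma_j=1$ if level $j$ is bad, and $\gamma_j=q/2$ otherwise. Successive conditioning gives
\[
 \E\prod_{j=1}^b\gamma_j\mathbf 1[W(\Pi_j)=w(\Pi_j)]\le1.
\]
The product is at least $(q/2)^{b-m}$ when $W=w$ and $\mathcal E$ fails. This proves Fact 2.

\medskip
Since $q^m\le2^{AK}\le2^b$, the two facts and \eqref{moment} give
\[
 \eta/2\le(2/q)^{b-m}q^bN^{-b}\le(4/N)^b\le2^{-b}.
\]
This contradicts $b\ge LAK>8AK+1$.
\end{proof}

\subsection{The number of functionals with large bias}

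\begin{prop}\label{spectrum}
Let $M\ge AL^{42}$. Over any $M$ blocks, at most $2^{M/L}$ functionals in $S_M^*$ have bias at least $2^{-A}$.
\end{prop}

\begin{proof}
Suppose that there are more. We build a tree forbidden by Proposition~\ref{notree}. Set aside $d$ blocks, and process the other $M-d$ one at a time. Each will be either \emph{marked} or \emph{deleted}.

Suppose that $i$ blocks have been processed and $b$ of them marked. At this stage we have a collection of trees of depth $b$ in $S_{M-i+b}^*$. They have the same nodes, one in each marked block, and pairwise distinct bases in $S_{M-i}^*$. The \emph{excess} of a tree is the average bias of its leaves over the $M-i+b$ undeleted blocks, minus $2^{-A-1}$. All trees in the collection have positive excess, and $\Phi$ denotes the total excess. We start with the given functionals as trees of depth $0$, so initially $\Phi\ge2^{M/L-A-1}$.

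Let $B$ be the next block. For $y\in B$, say that a tree with base $\xi$ \emph{collides at $y$} if another tree in the collection has a base $\xi'$ with $(x-y)\xi=(x-y)\xi'$. There are two cases.

\begin{itemize}
\item Suppose that for some $y\in B$ the trees colliding at $y$ have total excess at least $\Phi/(L^2N)$. Mark $B$ and make $y$ the next node. Group the colliding trees by the value of $(x-y)\xi$. Each group has between $2$ and $q$ members, whose bases differ by non-zero multiples of $\ev_y$. In each group, join the two trees of largest excess into one tree of depth $b+1$, the new bit choosing between them. Its excess is the mean of theirs, so it is at least $1/q$ times the total excess of the group. Keep only the joined trees. The new total is at least $\Phi/(L^2Nq)\ge\Phi/q^2$, since $L^2N\le MN\le q$.

\item Otherwise, discard every tree that collides at some point of $B$. This removes at most $\Phi/L^2$. Delete $B$, choose $y\in B$, and multiply all remaining leaves by $x-y$. This preserves \eqref{tree}, because $(x-y)\ev_{y_j}=(y_j-y)\ev_{y_j}$ and $y\ne y_j$. The bases remain distinct. By the triangle inequality, the old bias of a leaf $X$ is at most the average over $y\in B$ of the new bias of $(x-y)X$. So $y$ can be chosen to make the total excess at least $(1-L^{-2})\Phi$. Then discard the trees whose excess is no longer positive.
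\end{itemize}

At the end the bases lie in $S_d^*$, so there are at most $q^{d+1}$ trees and $\Phi\le q^{d+1}$. If $b$ is the final depth, then
\[
 q^{d+1}\ge\Phi\ge2^{M/L-A-1}\cdot2^{-2M/L^2}\cdot q^{-2b}.
\]
Hence
\[
 2bL\ge\frac ML-\frac{2M}{L^2}-A-1-(d+1)L\ge\frac M{2L},
\]
and $b\ge M/(4L^2)\ge AL^{39}$. Since $\Phi>0$, at least one tree remains. It lies in $S_{b+d}^*$, its nodes avoid the $d$ blocks set aside, and its leaves have average bias greater than $2^{-A-1}$. This contradicts Proposition~\ref{notree}.
\end{proof}

\begin{thm}[Minor arc estimate]\label{minor}
Let $\rho\ge AL^{41}$ and $M=2L\rho$. Suppose that $X\in S_M^*$ satisfies $hX\ne0$ for every non-zero $h\in S_\rho$. Then the bias of $X$ over any $M$ blocks is less than $2^{1-A}$.
\end{thm}

\begin{proof}
Suppose not. Let $G$ run over the $N^\rho$ products over the first $\rho$ blocks. The average bias of $GX$ over the other $M-\rho$ blocks is at least $2^{1-A}$. So for at least $2^{-A}N^\rho>4^\rho$ products $G$, this bias is at least $2^{-A}$. By Proposition~\ref{spectrum}, there are at most $2^{(M-\rho)/L}<4^\rho$ functionals with such a bias. So $GX=G'X$ for two distinct products, and $h=G-G'$ contradicts the hypothesis.
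\end{proof}

\section{Structure of Deep Holes of RS Codes}\label{sec:structure}

In this section we prove Theorem~\ref{main}. To cover sublines we treat several words at once. For part (1) the reader may take $e=1$ throughout.

\subsection{Syndromes}
Put $r=n-k$. For $a\in\PP(\Fq)$ define $\ell_a\in S_1$ by $\ell_a=x-a$ if $a\in\Fq$, and $\ell_\infty=1$. For $E\subseteq D$ put $g_E=\prod_{a\in E}\ell_a\in S_{|E|}$.

The code $RS(D,n-1)$ has a single parity check $(w_a)_{a\in D}$, and all its entries are non-zero. Comparing dimensions shows that $v\in RS(D,j)$ if and only if $\sum_aw_av_af(a)=0$ for all $f\in S_{n-j-1}$. The \emph{syndrome} of words $u_1,\dots,u_e$ is the linear functional
\[
 \Lambda:S_{r-1}^e\to\Fq,\qquad\Lambda(f_1,\dots,f_e)=\sum_{i=1}^e\sum_{a\in D}w_a(u_i)_af_i(a).
\]
For any functional $\Lambda$ on $S_j^e$ and any $g\in S_i$, define $g\Lambda$ on $S_{j-i}^e$ as before. An \emph{annihilator of degree $\rho$} of $\Lambda$ is a non-zero $h\in S_\rho^e$ with $\Lambda(fh)=0$ for all $f\in S_{j-\rho}$. The syndrome has the following two properties.
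\begin{enumerate}
\item[(S1)] A non-zero $h\in S_\rho^e$ is an annihilator if and only if $\sum_ih_iu_i\in RS(D,k+\rho)$.
\item[(S2)] Let $|E|=r-t$. Then $g_E\Lambda=0$ if and only if each $u_i$ agrees with a codeword on the $k+t$ points of $D\setminus E$.
\end{enumerate}
The first is immediate. For the second, $g_E\Lambda=0$ says that each $g_Eu_i$ is given by an element of $S_{n-t-1}$. This element vanishes on $E$, so it is $g_E$ times an element of $S_{k-1}$. The converse is clear.

\begin{lem}\label{reduce}
Let $\Lambda$ be a functional on $S_j^e$ with no annihilator of degree $\rho$, where $j\ge(e+1)(\rho+1)$. Then for all but at most $e(\rho+1)$ points $a\in\PP(\Fq)$, the functional $\ell_a\Lambda$ has no annihilator of degree $\rho$.
\end{lem}

\begin{proof}
Let $V$ be the space consisting of $0$ and the annihilators of $\Lambda$ of degree $\rho+1$. We claim that a basis of $V$ is linearly independent over $\Fq(x)$. Otherwise Cramer's rule gives a non-trivial relation whose coefficients are polynomials of degree at most $e(\rho+1)$. Collecting powers of $x$ and dividing by the lowest one, we obtain
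\[
 \sum_{i=0}^{e(\rho+1)}x^iv_i=0,\qquad v_i\in V,\quad v_0\ne0.
\]
Then $h=v_0/x=-\sum_{i\ge1}x^{i-1}v_i$ is a non-zero element of $S_\rho^e$. The first expression gives $\Lambda(x^ih)=0$ for $1\le i\le j-\rho$. The second gives $\Lambda(h)=0$, by the lower bound on $j$. So $h$ is an annihilator of degree $\rho$. This contradiction proves the claim.

If $h$ is an annihilator of $\ell_a\Lambda$ of degree $\rho$, then $\ell_ah$ is a non-zero element of $V$ vanishing at $a$. So all maximal minors of a basis matrix of $V$ vanish at $a$. By the claim, one of these minors is a non-zero form of degree at most $e(\rho+1)$.
\end{proof}

\begin{lem}\label{block}
Let $L>400$, $q<2^L$ and $N=L^5$. Suppose that a subset of $\Fq$ has at least $N$ points, and at least $N$ points outside each proper subline. Then it contains a block.
\end{lem}

\begin{proof}
Choose any $L^4$ of its points. Call a proper subline \emph{heavy} if it misses fewer than $L^3$ of them. Two heavy sublines share at least three points, so they coincide if they belong to the same subfield. Hence there are fewer than $L$ heavy sublines. For each one, add $L^3$ points outside it. We now have at most $2L^4$ points, and at least $L^3=N/L^2$ of them lie outside each proper subline. Add arbitrary points until there are $N$.
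\end{proof}

\subsection{Proof of the structure theorem}

\begin{prop}\label{interleaved}
Let $L>400$ be an integer with $q^e<2^L$, and let $R=tL^{50}$. Let $D\subseteq\PP(\Fq)$ be $R$-spread and let $k\ge R$. Suppose that $\sum_ih_iu_i\notin RS(D,k+R)$ for every non-zero $h\in S_R^e$. Then there are $k+t$ points of $D$ on which each of the words $u_1,\dots,u_e$ agrees with a codeword of $RS(D,k)$.
\end{prop}

\begin{proof}
The hypothesis implies that $r>R$. Put
\[
 A=tL+1,\qquad\rho=tL^{43},\qquad M=2L\rho,\qquad\rho'=\rho+t-1.
\]
Then $\rho\ge AL^{41}$ and $MN=2tL^{49}\le R-N$. By repeated use of Lemma~\ref{block}, choose $M$ disjoint blocks in $D\setminus\{\infty\}$.

By (S1), the syndrome $\Lambda$ has no annihilator of degree $R$. A non-zero multiple of an annihilator is an annihilator, so it has none of degree $\rho'$. We now choose $r-t-M$ distinct points $a$ of $D$ outside the blocks, one at a time. At each step we multiply the current functional by $\ell_a$, and we require that it still has no annihilator of degree $\rho'$.

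This is possible. Before each step the functional is defined on $S_j^e$ with $j\ge M\ge(e+1)(\rho'+1)$, because $e<L$. So Lemma~\ref{reduce} excludes at most $M$ points. The number of unused points outside the blocks exceeds
\[
 n-MN-(r-t-M)=k-MN+t+M>M.
\]

Let $E_0$ be the chosen set, and put $\Lambda'=g_{E_0}\Lambda$. This is a functional on $S_{M+t-1}^e$. For $h\in S_{t-1}^e$ define $X_h\in S_M^*$ by $X_h(f)=\Lambda'(fh)$. If $h\neq0$, then $X_h$ satisfies the hypothesis of Theorem~\ref{minor}, since $h'X_h=0$ with $0\ne h'\in S_\rho$ would make $h'h$ an annihilator of $\Lambda'$ of degree $\rho'$. So a random product $G$ over the $M$ blocks satisfies
\[
 \Pr[G\Lambda'=0]=q^{-et}\sum_{h\in S_{t-1}^e}\E_G\psi(X_h(G))\ge q^{-et}\bigl(1-q^{et}2^{-tL}\bigr)>0.
\]
Choose $G$ with $G\Lambda'=0$, and let $E$ consist of $E_0$ and the roots of $G$. Then $|E|=r-t$ and $g_E\Lambda=0$. Now apply (S2).
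\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $L\ge2$ and $2^L\ge q+1\ge n>L^{50}$, so $L>400$. Part (1) is the contrapositive of Proposition~\ref{interleaved} with $e=1$.

For part (2), start with the line $\PP(\Fq)$ and the set $D$. If a proper subline of the current line misses at most $R$ points of the current set, pass to that subline and discard those points. The process stops after fewer than $L$ steps. After a change of coordinates the final line is $\PP(F)$. The set $D'=D\cap\PP(F)$ is $R$-spread in $\PP(F)$, and $|D\setminus D'|\le RL$.

Let $\theta_1,\dots,\theta_e$ be a basis of $\Fq$ over $F$, with dual basis $\theta_1^*,\dots,\theta_e^*$ for the trace form. On $D'$ write $u=\sum_i\theta_iu_i$, where $u_i=\Tr_{\Fq/F}(\theta_i^*u)$. If all the $u_i$ agreed with codewords on the same $k+t$ points, then so would $u$, contrary to \eqref{far}. Since $|F|^e=q<2^L$, we may apply Proposition~\ref{interleaved} over $F$. It gives $h_1,\dots,h_e\in S_R$ with coefficients in $F$, not all zero, such that $\sum_ih_iu_i\in RS(D',k+R)$. Put $h=\sum_i\theta_i^*h_i$. Then $h\ne0$, and $\Tr_{\Fq/F}(hu)=\sum_ih_iu_i$ on $D'$.
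\end{proof}

For a non-zero $h\in S_R$, at most $q^R$ syndromes vanish on $hS_{r-1-R}$. So at most $q^{2R+1}$ cosets of $RS(D,k)$ have rank at most $R$, and we obtain a bound that does not depend on the length.

\begin{cor}\label{count}
If $D$ is $R$-spread and $k\ge R$, then at most $q^{2R+1}$ cosets of $RS(D,k)$ satisfy \eqref{far}.
\end{cor}

\subsection{Necessity of the hypotheses}\label{sec:sharp}

\begin{exm}[The rank can grow with $q$]
Let $q=p$ be prime and $D=\{1,\dots,n\}$. Let $u=x^{k+j}$, where $j\ge1$, $n^{2j}<p$ and $k+2j<n$. The divided difference of $u$ at any $k+1$ points of $D$ is the complete symmetric polynomial of degree $j$ in these points. It is an integer between $1$ and $n^{2j}$, so it is non-zero modulo $p$. Hence $u$ is a deep hole. For non-zero $h\in S_j$, the degree of $hu$ lies between $k+j$ and $n-1$. So $u$ has rank greater than $j$. If $n=L^{52}$ and $k=L^{51}$, we may take $j$ of order $L/\log L$.
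\end{exm}

\begin{exm}[Sublines]
Suppose that all but at most $t-1$ points of $D$ lie in a proper subfield $F$, and put $D'=D\cap F$. Take $\theta\in\Fq\setminus F$ and any function $v:D'\to F$. Let $u=x^k+\theta v$ on $D'$, and $u=0$ elsewhere. Applying an $F$-linear map $\Fq\to F$ that fixes $1$ and kills $\theta$, we see that no codeword agrees with $u$ on $k+1$ points of $D'$. So $u$ satisfies \eqref{far}. These words lie in at least $2^{n-k-t}$ cosets. If $n-k>t+(2R+1)L$, some of them have rank greater than $R$.
\end{exm}

\begin{exm}[Small dimension]
Let $t=1$. A random word fails \eqref{far} with probability at most $\binom n{k+1}/q$. It has rank at most $R$ with probability at most $q^{2R+1-r}$. So if $n^{k+1}<q/2$ and $r>2R+1$, there are deep holes of rank greater than $R$. For $n=L^{51}$, this allows $k$ of order $L/\log L$.
\end{exm}

\section{Deciding Deep Holes}\label{sec:alg}

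In this section we turn the structure theorem into an algorithm. Words of large rank always have a close codeword, and words of small rank lead to a subset product problem with few states.

\begin{proof}[Proof of Theorem~\ref{alg}]
Since $n\le2^L$, all factors polynomial in $n$ and $q$ are absorbed in the stated running time. If $k<R$, interpolate $u$ on every $k$-subset of $D$ and test the resulting codewords. There are at most $n^k\le2^{RL}$ of them.

Now let $k\ge R$, so that $L>400$. Compute the syndrome $\Lambda$ of $u$. By (S2), we must find a set $E\subseteq D$ with $|E|=r-t$ and $g_E\Lambda=0$, or show that there is none. Decide by linear algebra whether $\Lambda$ has an annihilator of degree $R$.

\begin{itemize}
\item Suppose that it has an annihilator $h$ of degree $R$. Then $g_E\Lambda$ depends only on the class of $g_E$ in $S_{r-t}/hS_{r-t-R}$. Each space $S_j/hS_{j-R}$ has at most $q^R$ elements, and multiplication by $\ell_a$ maps it to $S_{j+1}/hS_{j+1-R}$. Go through the points of $D$ in order. For each $j\le r-t$, maintain the list of classes of $g_E$, where $E$ runs over the $j$-subsets of the points seen so far, together with one set $E$ for each class. At the end, test the sets stored for $j=r-t$. This takes time $2^{O(RL)}$.

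\item Suppose that it has none. Then we follow the proof of Proposition~\ref{interleaved} with $e=1$. The blocks are found as in Lemma~\ref{block}, by listing the proper sublines. Each point of $E_0$ is found by trying the candidates and testing for an annihilator. Finally we try all $N^M\le2^{RL}$ products $G$. One of them satisfies $G\Lambda'=0$ and gives the set $E$.
\end{itemize}
Once $E$ is known, the codeword is found by interpolation on $D\setminus E$.
\end{proof}

Corollary~\ref{cor} follows, because every evaluation set over a prime field is $R$-spread, and the deep holes of an affine RS code are the words satisfying \eqref{far} with $t=1$.

If $D$ is $R$-spread and $k\ge R$, we can also run the algorithm on each coset of rank at most $R$. This lists all cosets satisfying \eqref{far} in time $2^{O(tL^{51})}$. Taking $t=1$ and $t=2$, it constructs all the deep holes of any RS code, affine or projective, whose dimension is at least $2L^{50}$ and whose evaluation set is $2L^{50}$-spread.

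\begin{rem}
\begin{enumerate}
\item We have not optimized the exponent $50$, and Theorem~\ref{main} has content only for $q\geq2^{400}$. The examples show that the exponent cannot be less than $1$. It would be interesting to find its true value, and to decide whether deep holes can be recognized in time polynomial in $q$.
\item Theorem~\ref{alg} does not cover evaluation sets lying almost entirely on a proper subline. There Theorem~\ref{main}(2) gives a necessary condition for \eqref{far}, but we do not obtain a decision procedure.
\item Theorem~\ref{main} says nothing about bounded dimension. In particular, it does not settle the problem in~\cite{ZW} of finding all deep holes of projective RS codes when $k$ is small.
\end{enumerate}
\end{rem}

\begin{thebibliography}{99}

\bibitem{ARS} R. P. Anstee, L. R\'onyai and A. Sali, \emph{Shattering news}, Graphs Combin. 18 (2002), 59--73.

\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. 73 (2006), 380--398.

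\bibitem{BCPZZ} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng, \emph{Algorithmic list decoding of Reed-Solomon codes up to capacity}, arXiv:2609.08005.

\bibitem{CH} B. Chen and J. Huang, \emph{Deep holes of full-length Reed-Solomon codes}, arXiv:2610.29429.

\bibitem{CM} Q. Cheng and E. Murray, \emph{On deciding deep holes of Reed-Solomon codes}, Proc. TAMC 2007; arXiv:cs/0509065.

\bibitem{Dob} E. Dobrowolski, \emph{On the maximal modulus of conjugates of an algebraic integer}, Bull. Acad. Polon. Sci. 26 (1978), 291--292.

\bibitem{Fan} X. Fan, \emph{Deep holes of Reed-Solomon and projective Reed-Solomon codes}, arXiv:2610.31460.

\bibitem{Fang} W. Fang, \emph{The Cheng-Murray conjecture on deep holes of full-length Reed-Solomon codes}, arXiv:2610.31531.

\bibitem{GGG} V. Gandikota, B. Ghazi and E. Grigorescu, \emph{NP-hardness of Reed-Solomon decoding, and the Prouhet-Tarry-Escott problem}, SIAM J. Comput. 47 (2018); arXiv:1611.03069.

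\bibitem{GV} V. Guruswami and A. Vardy, \emph{Maximum-likelihood decoding of Reed-Solomon codes is NP-hard}, IEEE Trans. Inform. Theory 51 (2005); arXiv:cs/0405005.

\bibitem{Kaipa} K. Kaipa, \emph{Deep holes and MDS extensions of Reed-Solomon codes}, IEEE Trans. Inform. Theory 63 (2017); arXiv:1612.05447.

\bibitem{Kon} S. V. Konyagin, \emph{Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. 198 (1992), 111--124.

\bibitem{LW} Y. Li and D. Wan, \emph{On error distance of Reed-Solomon codes}, Sci. China Ser. A 51 (2008), 1982--1988.

\bibitem{Merai} L. M\'erai, \emph{Smooth polynomials with several prescribed coefficients}, arXiv:2307.10280.

\bibitem{WZ} D. Wan and J. Zhang, \emph{NP-hardness of bounded distance decoding for Reed-Solomon codes}, arXiv:2609.29120.

\bibitem{ZW} J. Zhang and D. Wan, \emph{Explicit deep holes of Reed-Solomon codes}, arXiv:1711.02292.

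\bibitem{ZWK} J. Zhang, D. Wan and K. Kaipa, \emph{Deep holes of projective Reed-Solomon codes}, IEEE Trans. Inform. Theory 66 (2020); arXiv:1901.05445.

\bibitem{ZCL} J. Zhuang, Q. Cheng and J. Li, \emph{On determining deep holes of generalized Reed-Solomon codes}, IEEE Trans. Inform. Theory 62 (2016), 199--207.

\end{thebibliography}
\end{document}
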